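\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\nucdim}{\operatorname{dim_{nuc}}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lsp}{\operatorname{span}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title{Graph $C^*$-algebras have nuclear dimension at most one}
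\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Graph algebras, nuclear dimension, Deaconu--Renault groupoids}
\subjclass[2020]{Primary: 46L05, 46L35}

\begin{document}

\begin{abstract}
Let $E$ be a countable directed graph. We prove that the nuclear dimension of $C^*(E)$
is~1 if $E$ has a cycle, and~0 otherwise. More generally, the $C^*$-algebra of any
partially defined local homeomorphism of a second-countable, totally disconnected, locally
compact Hausdorff space has nuclear dimension at most~1.
\end{abstract}

\maketitle

\section{Introduction}

Nuclear dimension, due to Winter and Zacharias \cite{WZ}, extends covering dimension from
spaces to $C^*$-algebras. Its finiteness is a central hypothesis in the classification of
simple nuclear $C^*$-algebras. Its exact value for nonsimple algebras is much less well
understood, in part because the general estimate for an extension,
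$\nucdim(A) \le \nucdim(I) + \nucdim(A/I) + 1$, deteriorates at each step of a composition
series. Graph algebras are a natural test case. They can have complicated ideal lattices,
but are built from pieces of dimension at most~1. It has been conjectured that they all
have nuclear dimension at most~1 (see \cite[Problem~LXXXIII]{STW} and \cite{EFS}).

Informally, nuclear dimension at most~1 means that the identity map is close to a sum of
two maps, called colours, each of which passes to a finite-dimensional algebra and returns
by an orthogonality-preserving map. The model is $C(\TT)$. Cover the circle by an even
number of short arcs, colour them alternately, and take a subordinate partition of unity.
If $t$ is the sum of the functions of the first colour, then $ta$ is close to their span,
and $(1-t)a$ is close to the span of the others.

Winter and Zacharias used classification theory to find such approximations for the Cuntz
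algebras $\Oo_n$. Ruiz, Sims and Tomforde \cite{RST} extended the method to graphs. They
proved that $\nucdim(C^*(E)) \le 2$ if $C^*(E)$ has a purely infinite gauge-invariant ideal
with AF quotient, and that the value is~1 if this ideal has finitely many ideals. The
bound~1 was later obtained for separable nuclear $\Oo_\infty$-stable algebras \cite{BGSW},
the Toeplitz and Cuntz--Toeplitz algebras \cite{BW, Easo}, certain extensions with
Kirchberg ideals \cite{ENSW}, and stably finite graph algebras \cite{aHW}. Faurot and
Schafhauser \cite{FS} obtained the bound~2 under Condition~(K).

Most recently, Evington, Faurot and Schafhauser \cite{EFS} proved the bound~2 for all
graphs, and the bound~1 for a class that includes the graphs with Condition~(K). (They also
report a slightly weaker general bound due to J.~Wu and V.~Wu.) They work up the ideal
lattice, merging colours by means of a $KK$-uniqueness theorem. An extra colour is needed
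when an ideal $C(\TT) \otimes \Kk$ is attached, and the conjecture remained open even for
the graph consisting of two loops joined by an edge.

We prove the conjecture in full (Theorem~\ref{thm:graphs}). In fact we show that
$\nucdim(C^*(X,\sigma)) \le 1$ for every partially defined local homeomorphism $\sigma$ of
a totally disconnected space $X$ (Theorem~\ref{thm:main}). Wei \cite{Wei1} proved this for
surjective local homeomorphisms of compact spaces without periodic points. For
homeomorphisms with periodic points, the estimate of Hirshberg and Wu \cite{HW} gives the
bound~4, and for the algebra of the even shift the value was known to be 1~or~2
\cite{Wei2}. Our proof uses no classification theorem and no induction over ideals.

As in \cite{HW}, we treat short periodic orbits separately. Away from them, the two colours
alternate along orbits. Near such an orbit the generators look like matrices, indexed by a
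tree of preimages, over the algebra of a single partial isometry. That algebra has a circle
in its spectrum, and so requires both colours, say $t$ and $1-t$. The difficulty is to
remove the dependence on $t$ as we move out along the tree. One colour can be scaled down
to~0, but the other must then rise from $t$ to~1, with a shape that depends on $t$. The new
step is to absorb this change of shape. We find $m$ copies of the transition region further
out in the tree, and give the rising colour the heights $1/m, 2/m, \dots, 1$ on them. Up to
reordering and an error of $1/m$, the list $(\tau, 1/m, \dots, 1)$ does not depend on
$\tau \in [0,1]$. An almost central unitary therefore converts the rising colour into the
orthogonal sum of a scaled copy of $t$ and a term not involving $t$.

\medskip

The sections are arranged as follows. Section~\ref{sec:subspaces} gives a criterion for
nuclear dimension at most~1. Section~\ref{sec:absorption} contains the absorption argument.
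Section~\ref{sec:ppi} deals with the algebra of one partial isometry, and
Section~\ref{sec:dynamics} with the dynamics. We prove the main theorem in
Section~\ref{sec:main}, and apply it to graphs and other examples in
Section~\ref{sec:graphs}.

\section{Order-zero subspaces}\label{sec:subspaces}

In this section we show that, given almost central elements describing the colours, only
the ranges of the returning maps need to be constructed.

A completely positive map has \emph{order zero} if it preserves orthogonality of positive
elements. We have $\nucdim(A) \le 1$ if the identity of $A$ is a point-norm limit of maps
$\varphi\circ\psi + \varphi'\circ\psi'$, where $\psi, \psi'$ are completely positive
contractions into finite-dimensional $C^*$-algebras and $\varphi, \varphi'$ are completely
positive order-zero contractions \cite{WZ}.

\begin{dfn}
An \emph{order-zero subspace} of $A$ is the range of a completely positive order-zero map
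from a finite-dimensional $C^*$-algebra to $A$.
\end{dfn}

Finite-dimensional $C^*$-subalgebras are order-zero subspaces, and the class is closed
under unitary conjugation and finite orthogonal sums. If $F$ is a finite-dimensional
$C^*$-algebra and $N \subseteq C$ is spanned by finitely many mutually orthogonal positive
elements, then $F \otimes N$ is an order-zero subspace of $F \otimes C$.

\begin{lem}\label{lem:criterion}
Let $A_0$ be a dense subset of a unital $C^*$-algebra $A$. Suppose that for each finite
$\Ff \subseteq A_0$ and $\eps > 0$ there are positive contractions $h_n \in A$ and
order-zero subspaces $L_n, L'_n$ such that, for all $a \in \Ff$, we have
$\|[h_n,a]\| \to 0$,
\[
\limsup_n \dist(h_n a, L_n) \le \eps \quad\text{and}\quad
\limsup_n \dist((1-h_n)a, L'_n) \le \eps.
\]
Then $\nucdim(A) \le 1$.
\end{lem}
\begin{proof}
Let $L = \varphi(F)$ be an order-zero subspace. After discarding and rescaling summands, we
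may assume that $\varphi$ has norm~1 on each simple summand of $F$. By \cite{WZ0} there is
a homomorphism $\rho : C_0((0,1]) \otimes F \to A$ with
$\rho(\operatorname{id} \otimes x) = \varphi(x)$. Our normalization ensures that evaluation
at~1 vanishes on $\ker\rho$, and so defines a homomorphism from the range of $\rho$ to $F$.
Arveson's theorem extends this to a completely positive contraction $\psi : A \to F$, and
$\psi\circ\varphi = \operatorname{id}_F$. Thus $\varphi\circ\psi$ is a contraction fixing
$L$, and $\|\varphi(\psi(x)) - x\| \le 2\dist(x,L)$ for all $x \in A$.

Choose such maps for $L_n$ and $L'_n$. For large $n$, the map
\[
a \mapsto \varphi_n\big(\psi_n(h_n^{1/2} a h_n^{1/2})\big)
 + \varphi'_n\big(\psi'_n((1-h_n)^{1/2} a (1-h_n)^{1/2})\big)
\]
is within $5\eps$ of the identity on $\Ff$. These maps have norm at most~2, so density of
$A_0$ completes the proof.
\end{proof}

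\section{Absorption along trees}\label{sec:absorption}

In this section we carry out the absorption argument in an algebra of matrix-valued
functions, and then represent that algebra almost centrally on any tree. The use of slowly
varying rotations is Berg's technique \cite{Berg}. Shifting along a finely spaced list of
summands is familiar from Voiculescu's work on quasidiagonality and homotopy \cite{Voi}.

\begin{ntn}\label{ntn:Z}
Fix $m \ge 1$, and index the matrix units $\theta_{i,l}$ of $M_{m+1}$ by $0, \dots, m$. Put
\[
Z_m = \{z \in C([0,4], M_{m+1}) : z(0) \in \CC\theta_{0,0},\ z(4) = 0\},
\]
and define a character $\chi$ of $Z_m$ by $z(0) = \chi(z)\theta_{0,0}$. Let $g_0, b_0, k_0$
be the functions on $[0,4]$ that are linear between consecutive integers and whose values
at $0,1,2,3,4$ are, respectively,
\[
(1,1,0,0,0), \qquad (0,1,1,0,0), \qquad (0,0,1,0,0).
\]
With $\Lambda = \diag(1/m, 2/m, \dots, 1) \in M_m$, define positive elements of $Z_m$ by
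\[
g = g_0 \oplus 0, \qquad b = 0 \oplus b_0\Lambda, \qquad k = k_0 \oplus b_0\Lambda.
\]
They satisfy
\begin{equation}\label{eq:gbk}
\|k+g\| \le 1, \quad (k+g)g = g, \quad bg = 0, \quad \chi(g) = 1, \quad
\chi(b) = \chi(k) = 0.
\end{equation}
\end{ntn}

\begin{lem}\label{lem:absorb}
There is a continuous path $(U_\tau)_{\tau \in [0,1]}$ of unitaries in $C([0,4], M_{m+1})$
such that $U_\tau - 1 \in \ker\chi$ and
\[
\|U_\tau (k + \tau g) U_\tau^* - (b + \tau g)\| \le 6/m \quad\text{for all $\tau$.}
\]
\end{lem}
\begin{proof}
Let $\xi_0, \dots, \xi_m$ be the standard basis. For $0 \le l \le m$, let $Q(l/m)$ be the
permutation matrix that sends $\xi_0$ to $\xi_l$, sends $\xi_i$ to $\xi_{i-1}$ for
$1 \le i \le l$, and fixes the other $\xi_i$. Then $Q(0) = 1$, and
$Q(l/m)^*(0 \oplus \Lambda)Q(l/m)$ is within $1/m$ of $(l/m) \oplus \Lambda$. The matrix
$Q((l+1)/m)Q(l/m)^*$ is the transposition of $\xi_l$ and $\xi_{l+1}$. Join it to~1 through
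unitaries that fix the other basis vectors. Conjugation by these unitaries moves
$0 \oplus \Lambda$ by at most $1/m$. So $Q$ extends to a continuous path of unitaries with
\begin{equation}\label{eq:Q}
\|Q(\tau)(\tau \oplus \Lambda)Q(\tau)^* - 0 \oplus \Lambda\| \le 3/m
\quad\text{for $\tau \in [0,1]$.}
\end{equation}
Define
\[
U_\tau(d) = \begin{cases}
1 & \text{if $0 \le d \le 1$}\\
Q(\tau g_0(d))^*\, Q(k_0(d) + \tau g_0(d)) & \text{if $1 \le d \le 2$}\\
Q(1) & \text{if $2 \le d \le 3$,}
\end{cases}
\]
and on $[3,4]$ let $U_\tau$ follow a fixed unitary path from $Q(1)$ to~1. This is jointly
continuous, and $U_\tau(0) = U_\tau(4) = 1$. The functions $k + \tau g$ and $b + \tau g$
agree on $[0,1]$ and vanish on $[3,4]$. On $[1,2]$ they are
$(k_0 + \tau g_0) \oplus \Lambda$ and $\tau g_0 \oplus \Lambda$, and on $[2,3]$ they are
$b_0(1 \oplus \Lambda)$ and $b_0(0 \oplus \Lambda)$. So the estimate follows
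from~\eqref{eq:Q}.
\end{proof}

Let $\Ww$ be a finite alphabet. A \emph{tree} is a set $T$ of finite words in $\Ww$ that
contains the empty word $\varnothing$ and is closed under deleting the first letter. For
$W \in \Ww$, define an operator $S_W$ on $\ell^2(T)$ by $S_W\xi_\alpha = \xi_{W\alpha}$ if
$W\alpha \in T$, and $S_W\xi_\alpha = 0$ otherwise. For $z \in Z_m$, put
\[
\omega_n(z) = \max_{0 \le l < 4n} \|z((l+1)/n) - z(l/n)\|,
\]
so that $\omega_n(z) \to 0$ as $n \to \infty$.

\begin{lem}\label{lem:tree}
Let $T$ be a tree and let $m,n,p \ge 1$. There are an integer $R > p$ and a representation
$\Pi$ of $Z_m$ on $\ell^2(T)$ such that, for all $z \in Z_m$,
\begin{enumerate}
\item $\Pi(z)\xi_\alpha = \chi(z)\xi_\alpha$ if $|\alpha| < p$, and $\Pi(z)\xi_\alpha = 0$
if $|\alpha| \ge R$; and
\item $\|[\Pi(z), S_W]\| \le \omega_n(z)$ for all $W \in \Ww$.
\end{enumerate}
\end{lem}
\begin{proof}
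Define the \emph{type} of $\alpha \in T$ to be
$T[\alpha] = \{\beta : |\beta| \le 4n,\ \beta\alpha \in T\}$. There are finitely many types.
So there is $\ell \ge p$ such that the type of each word of length $\ell$ in $T$ (if there
are any) is shared by infinitely many words of $T$. For each $\alpha \in T$ of length
$\ell$, put $\alpha^{(0)} = \alpha$ and choose $\alpha^{(1)}, \dots, \alpha^{(m)} \in T$ of
the same type. We can arrange that the lengths of all the chosen words exceed
$\ell + 4n + 1$ and differ pairwise by more than $4n+1$. The subspaces
\[
H_{\beta,\alpha} = \lsp\{\xi_{\beta\alpha^{(i)}} : 0 \le i \le m\} \cong \CC^{m+1}
\qquad (|\alpha| = \ell,\ \beta \in T[\alpha])
\]
are then mutually orthogonal. Let $\Pi(z)$ act as $z(|\beta|/n)$ on $H_{\beta,\alpha}$, as
$\chi(z)$ on $\xi_\gamma$ for $|\gamma| < \ell$, and as~0 on the remaining basis vectors.
This representation satisfies~(1) for large $R$. Since $z(0) = \chi(z)\theta_{0,0}$, the
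operator $\Pi(z)$ acts as $\chi(z)$ on $\xi_{\alpha^{(0)}}$ and as~0 on
$\xi_{\alpha^{(i)}}$ for $i \ge 1$.

If $|\beta| = l < 4n$, then $S_W$ either annihilates $H_{\beta,\alpha}$ or carries it onto
$H_{W\beta,\alpha}$ preserving the index $i$. In both cases $[\Pi(z), S_W]$ agrees on
$H_{\beta,\alpha}$ with $S_W\big(z((l+1)/n) - z(l/n)\big)$. The commutator vanishes on all
other basis vectors. For $\xi_\gamma$ with $|\gamma| < \ell$, this is because $\Pi(z)$ acts
as $\chi(z)$ on both $\xi_\gamma$ and $S_W\xi_\gamma$. In the remaining cases, including
$|\beta| = 4n$, it annihilates both. So $[\Pi(z), S_W]$ is the product of $S_W$ and a
block-diagonal operator of norm at most $\omega_n(z)$.
\end{proof}

\section{Power partial isometries}\label{sec:ppi}

In this section we colour the algebra that describes motion near a periodic orbit. It is an
extension of a quotient of $C(\TT)$ by an AF ideal, and we make the contribution of the
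ideal orthogonal to one of the two colours of the circle. That idea is due to Brake and
Winter \cite{BW}. We implement it using Lin's theorem that the multiplier algebra of a
separable AF algebra has real rank zero \cite{Lin1, Lin2}. We also use that finite families
of mutually orthogonal positive contractions lift from quotients \cite{Loring}.

Let $C = C^*(1,w)$, where $w$ is a \emph{power partial isometry}; that is, the elements
$w^iw^{*i}$ and $w^{*l}w^l$ are commuting projections. Put $r = (ww^*)(w^*w)$, and let $J$
be the ideal of $C$ generated by $1-r$.

\begin{lem}\label{lem:ppi}
Let $\Gg \subseteq C$ be finite and let $\eps > 0$. There are positive contractions
$t,t' \in rCr$, a projection $q \in J$, and subspaces $N \subseteq C$ and
$N' \subseteq (1-q)C(1-q)$, each spanned by finitely many mutually orthogonal positive
elements, such that
\begin{enumerate}
\item $\|[t,x]\| < \eps$ and $\dist(tx,N) < \eps$ for $x \in \Gg$;
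\item $\|[t',x]\| < \eps$ and $\dist(t'x,N') < \eps$ for $x \in \Gg$; and
\item $\|(1-t) - q(1-t)q - t'\| < \eps$.
\end{enumerate}
\end{lem}
\begin{proof}
We first check that $J$ is AF. Let $\Delta$ be the commutative AF algebra generated by~1
and the $w^iw^{*i}$ and $w^{*i}w^i$. Since $w\Delta w^*$ and $w^*\Delta w$ lie in $\Delta$,
the subspaces $\Delta w^i$ and $\Delta w^{*i}$, $i \ge 0$, have dense span in $C$. The
projection $d = 1 - ww^*$ satisfies $dw = 0$, so $dCd = \Delta d$. The ideal generated by
$d$ is Morita equivalent to $dCd$, and is therefore AF. The same holds for $1 - w^*w$, and
$J$ is the sum of these two ideals. Since extensions of AF algebras are AF, so is $J$.

Let $\pi : C \to C/J$ be the quotient map. The unitary $\pi(w)$ generates $C/J$. Take a
partition of unity on $\TT$, subordinate to short arcs, that consists of two families of
mutually orthogonal functions. Evaluate them at $\pi(w)$ and lift to two families $(c_i)$
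and $(c'_i)$ of mutually orthogonal positive contractions in $rCr$. Put $c = \sum c_i$ and
$c' = \sum c'_i$. Then $1 - c - c'$, $[c,x]$ and $[c',x]$ belong to $J$ for all $x \in C$.
If the arcs are short enough, then for each $x \in \Gg$ there are scalars with
\begin{equation}\label{eq:arcs}
\Big\|\pi\Big(cx - \sum \lambda_i c_i\Big)\Big\| < \eps \quad\text{and}\quad
\Big\|\pi\Big(c'x - \sum \lambda'_i c'_i\Big)\Big\| < \eps.
\end{equation}

Let $(e_l)$ be an approximate identity for $J$ that is quasicentral in $C$. The elements
$\nu_i = c_i^{1/2}(1-e_l)c_i^{1/2}$ are mutually orthogonal. As $l \to \infty$, we have
$\nu_i - (1-e_l)c_i \to 0$, and $\|(1-e_l)y\| \to \|\pi(y)\|$ for $y \in C$. So for a large
$l$, the element $t = \sum \nu_i$ and the space $N = \lsp\{\nu_i\}$ satisfy~(1). Fix them.

Next we find projections $q_l \in J$ with $q_l \ge 1-r$ such that $q_l y \to y$ for
$y \in J$ and $[q_l, c'_i] \to 0$ for each $i$. The multiplier algebra of $rJr$ has real
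rank zero, and hence so do its hereditary subalgebras \cite{BP}. So the multipliers defined
by the $c'_i$ can be approximated arbitrarily well by mutually orthogonal self-adjoint
multipliers with finite spectrum. These are linear combinations of mutually orthogonal
multiplier projections $P_j$ with sum~1. Each $P_j(rJr)P_j$ has an approximate identity of
projections. Adding one sufficiently large projection from each to $1-r$, and using better
and better approximations, gives the $q_l$.

As $l \to \infty$ the elements $(1-q_l)c'_i(1-q_l)$ are asymptotically orthogonal. Lifting
from the quotient of $\prod_l (1-q_l)C(1-q_l)$ by the direct sum, we see that they are
asymptotically equal to mutually orthogonal positive elements $\nu'_i \in (1-q_l)C(1-q_l)$.
Put $q = q_l$, $t' = (1-q)c'(1-q)$ and $N' = \lsp\{\nu'_i\}$. For large $l$, (2) follows
from~\eqref{eq:arcs} as before. Finally, $y = 1 - t - c'$ belongs to $J$, so
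\[
q_l(1-t)q_l + (1-q_l)c'(1-q_l) = q_l y q_l + q_l c' q_l + (1-q_l)c'(1-q_l) \to y + c' = 1-t.
\]
This gives~(3).
\end{proof}

\section{Markers and periodic points}\label{sec:dynamics}

In this section we construct neighbourhoods of the short periodic orbits of a local
homeomorphism, and a set of markers outside them.

Let $X$ be a second-countable, totally disconnected, locally compact Hausdorff space, let
$D \subseteq X$ be open, and let $\sigma : D \to X$ be a local homeomorphism. Iterates of
$\sigma$ have their natural domains. The \emph{forward orbit} of $x$ is the sequence
$x, \sigma(x), \dots$, and is called \emph{infinite} if all its terms are defined. We write
$C^*(X,\sigma)$ for the $C^*$-algebra of the Deaconu--Renault groupoid
$\{(x, i-l, y) : \sigma^i(x) = \sigma^l(y)\}$; see \cite{Renault}. If $W \subseteq D$ is
compact open and $\sigma|_W$ is injective, let $s_W$ be the indicator function of
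$\{(x,1,\sigma(x)) : x \in W\}$. The $s_W$ and $C_0(X)$ generate $C^*(X,\sigma)$, and
\[
s_Ws_W^* = 1_W, \quad s_W^*s_W = 1_{\sigma(W)}, \quad 1_V s_W = s_{V \cap W}, \quad
s_W f = (f\circ\sigma)s_W
\]
for compact open $V$ and $f \in C_0(X)$.

For the rest of the section, $X$ and $D$ are compact. Images and preimages of clopen sets
are then clopen. Fix a finite partition $\Ww$ of $D$ into clopen sets on which $\sigma$ is
injective. For a word $\alpha = W_1 \dots W_l$ in $\Ww$, put
$s_\alpha = s_{W_1} \cdots s_{W_l}$ and
\[
\Ran(\alpha) = \{y : \sigma^{i-1}(y) \in W_i \text{ for } 1 \le i \le l\}, \qquad
\Dom(\alpha) = \sigma^l(\Ran(\alpha)),
\]
with $s_\varnothing = 1$. We write $x \mapsto \alpha\cdot x$ for the inverse of the
homeomorphism $\sigma^l : \Ran(\alpha) \to \Dom(\alpha)$.

For clopen $D' \subseteq D$, let $A(D')$ be the $C^*$-subalgebra generated by $C(X)$ and the
$s_{W \cap D'}$, $W \in \Ww$. It does not depend on $\Ww$.

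\begin{lem}\label{lem:AF}
If $D'$ contains no infinite forward orbit, then $A(D')$ is AF.
\end{lem}
\begin{proof}
We may assume that $D'$ is the union of a subset $\Ww'$ of $\Ww$. For words $\alpha$ in
$\Ww'$, put $v_\alpha = s_\alpha 1_{X \setminus D'}$. By compactness, points leave $D'$ in
bounded time. So only finitely many $v_\alpha$ are nonzero, and their range projections lie
in $C(X)$ and sum to~1. We have $f = \sum_\alpha v_\alpha(v_\alpha^* f v_\alpha)v_\alpha^*$
for $f \in C(X)$, and $s_W = \sum_\alpha v_{W\alpha}v_\alpha^*$ for $W \in \Ww'$. Hence
$A(D') = \sum_{\alpha,\beta} v_\alpha C(X) v_\beta^*$ is isomorphic to a corner of a matrix
algebra over $C(X)$.
\end{proof}

The next lemma is a one-sided form of Krieger's marker lemma \cite{Krieger}. For the
aperiodic surjective case, see \cite[Lemma~4.1]{Wei1}.

\begin{lem}\label{lem:markers}
Let $O \subseteq X$ be a clopen set containing no point of period at most $2n$. There is a
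clopen $M \subseteq O$ such that $M \cap \sigma^{-l}(M) = \emptyset$ for $1 \le l \le 2n$,
and the forward orbit of every point of $O$ meets $M$.
\end{lem}
\begin{proof}
For $B \subseteq X$ write $B^- = \bigcup_{l=1}^{2n} \sigma^{-l}(B)$. Partition $O$ into
finitely many clopen sets $O_1, O_2, \dots$ with $O_i \cap O_i^- = \emptyset$. Put
\[
B_i = O_i \setminus (B_1 \cup \dots \cup B_{i-1})^-, \qquad B = \bigcup_i B_i, \qquad
M = B \setminus B^-.
\]
Then $M \cap M^- = \emptyset$, and the forward orbit of each point of $O$ meets $B$. If
$x \in B_i \setminus M$, then $\sigma^l(x) \in B_j$ for some $j$ and some $1 \le l \le 2n$,
and the construction forces $j > i$. So every point of $B$ eventually reaches $M$.
\end{proof}

For a finite tree $T$, write $M_T = B(\ell^2(T))$, with matrix units
$\theta_{\alpha,\beta}$.

\begin{prp}\label{prp:towers}
Let $m,n \ge 1$. There are finitely many clopen sets $V_j$, words $\mu_j = W_j\alpha_j$ of
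length $p_j \ge 1$, integers $R_j > p_j$, trees $T_j$ of words of length at most $R_j$, and
homomorphisms $\Pi_j : Z_m \to M_{T_j}$ with the following properties.
\begin{itemize}
\item[(a)] We have $\alpha_j \in T_j$, $\mu_j \notin T_j$ and $V_j \subseteq \Ran(\mu_j)$,
and $V_j \subseteq \Dom(\alpha)$ for $\alpha \in T_j \cup \{\mu_j\}$. If $\alpha \in T_j$,
$|\alpha| < R_j$ and $W\alpha \notin T_j \cup \{\mu_j\}$, then
$V_j \cap \Dom(W\alpha) = \emptyset$.
\item[(b)] The sets $\alpha\cdot V_j$, for all $j$ and $\alpha \in T_j$, are mutually
disjoint. Their union $Y$ contains every point of period at most $2n$.
\item[(c)] Each $\Pi_j$ satisfies (1) and (2) of Lemma~\ref{lem:tree} for $T_j$, $p_j$ and
$R_j$.
\item[(d)] Every forward orbit contained in $Y' := \bigcup_{i=0}^{2n} \sigma^i(Y)$ contains
a point $v$ such that, for some $j$, we have $\sigma^{ip_j}(v) \in V_j$ for all $i \ge 0$.
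\end{itemize}
\end{prp}
\begin{proof}
Let $P$ be the compact set of points of period at most $2n$. The restriction $\sigma|_P$ is
a homeomorphism of finite order. Fix $x \in P$, with least period $p$, and let $\mu$ be the
word of length $p$ with $\mu\cdot x = x$. Consider the words $\alpha$ such that
$x \in \Dom(\alpha)$ and the forward orbit of $\alpha\cdot x$ first reaches $x$ at time
$|\alpha|$. They form a tree, on which $\alpha \mapsto \alpha\cdot x$ is injective. This
tree contains the proper suffixes of $\mu$, but not $\mu$. If $\alpha$ is in the tree,
$x \in \Dom(W\alpha)$ and $W\alpha$ is not in the tree, then $W\alpha\cdot x = x$, and so
$W\alpha = \mu$.

Apply Lemma~\ref{lem:tree} to obtain $R$ and $\Pi$, and let $T_x$ consist of the words in
the tree of length at most $R$. The conclusions of that lemma survive compression to
$\ell^2(T_x)$. Choose a clopen neighbourhood $G_x \subseteq \Ran(\mu)$ of $x$ that is
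contained in or disjoint from each $\Dom(\alpha)$ with $|\alpha| \le R$, and such that the
sets $\alpha\cdot G_x$, $\alpha \in T_x$, are mutually disjoint.

The set $P_x = \bigcap_{i \ge 0} \sigma^{ip}(P \cap G_x)$ is a clopen neighbourhood of $x$
in $P$, and $\sigma^p(P_x) = P_x$. Finitely many of the invariant sets
$\Omega_x = \bigcup_i \sigma^i(P_x)$, which are clopen in $P$, cover $P$. Let them
correspond to $x_1, x_2, \dots$, and write $p_j, \mu_j, R_j, T_j, \Pi_j, G_j$ for the data
attached to $x_j$. Put $P_j = P_{x_j} \setminus \bigcup_{i<j} \Omega_{x_i}$, and discard
those $j$ for which this is empty. Each $P_j$ is compact and $\sigma^{p_j}$-invariant, and
each periodic orbit in $P$ meets exactly one $P_j$. The compact sets
$\bigcup_{\alpha \in T_j} \alpha\cdot P_j$ are therefore mutually disjoint. So we can shrink
each $G_j$ to a clopen neighbourhood of $P_j$ in such a way that
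\begin{equation}\label{eq:disjoint}
\text{the sets $\alpha\cdot G_j$, for all $j$ and $\alpha \in T_j$, are mutually disjoint.}
\end{equation}
Let $\ell = 2n+1$, and define
\[
V_j = \{v : \sigma^{ip_j}(v) \in G_j \text{ for } 0 \le i \le \ell\} \supseteq P_j.
\]
Properties (a)--(c) now hold. (The orbit of a point of $P_j$ lies in the union of the sets
$\alpha\cdot P_j$ over the proper suffixes $\alpha$ of $\mu_j$, and hence in $Y$.)

To prove~(d), we claim that if $v \in V_j$ and $\sigma^{p_j}(v) \notin V_j$, then
$y := \sigma^{\ell p_j}(v)$ is not in $Y'$. Indeed, $\sigma^{(\ell+1)p_j}(v) \notin G_j$,
and so
\begin{equation}\label{eq:exit}
\sigma^{cp_j}(v) \in G_j \setminus V_j \quad\text{for $1 \le c \le \ell$.}
\end{equation}
In particular $y \notin Y$, by~\eqref{eq:disjoint}. Points of $Y$ remain in $Y$ until they
reach some $V_{j'}$. So if $y \in Y'$, then $y = \sigma^i(v')$ for some $v' \in V_{j'}$ and
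$1 \le i \le 2n$. Then $y \in \alpha\cdot G_{j'}$ for a proper suffix $\alpha$ of
$\mu_{j'}$, which is empty exactly when $p_{j'}$ divides $i$. By~\eqref{eq:disjoint} we have
$j' = j$ and $i = cp_j$ with $1 \le c < \ell$. Since $\sigma^{p_j}$ is injective on $G_j$,
we obtain $v' = \sigma^{(\ell-c)p_j}(v)$. This contradicts~\eqref{eq:exit}, and proves the
claim.

Now suppose that the forward orbit of $x$ lies in $Y'$. Write $x = \sigma^i(y)$ with
$y \in Y$ and $i \le 2n$. The whole forward orbit of $y$ then lies in $Y'$, and it contains
some $v \in V_j$. By the claim, $\sigma^{cp_j}(v) \in V_j$ for all $c \ge 0$. For large $c$
these points are on the forward orbit of $x$.
\end{proof}

\section{Local homeomorphisms and nuclear dimension}\label{sec:main}

In this section we combine the preceding constructions to prove our main result.

\begin{thm}\label{thm:main}
Let $X$ be a second-countable, totally disconnected, locally compact Hausdorff space, and
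let $\sigma$ be a local homeomorphism from an open subset of $X$ to $X$. Then
$\nucdim(C^*(X,\sigma)) \le 1$.
\end{thm}

Before the proof, we describe the generators near the periodic points. Suppose that $X$ and
$D$ are compact, and take the data of Proposition~\ref{prp:towers}. Put
\[
w_j = 1_{V_j}s_{\mu_j}1_{V_j}, \qquad C_j = C^*(1_{V_j}, w_j), \qquad
r_{j,K} = (w_j^Kw_j^{*K})(w_j^{*K}w_j^K) \quad (K \ge 1).
\]
Each $w_j$ is a power partial isometry. We write $J_j$ for the ideal of $C_j$ generated by
$1_{V_j} - r_{j,1}$. The projection $r_{j,K}$ is the indicator function of the set $V_{j,K}$
of points $v_0$ that lie in a chain $v_{-K}, \dots, v_K \in V_j$ with
$\sigma^{p_j}(v_i) = v_{i+1}$.

The partial isometries $u_{j,\alpha} = s_\alpha 1_{V_j}$, $\alpha \in T_j$, have initial
projections $1_{V_j}$ and mutually orthogonal ranges. So
$\theta_{\alpha,\beta} \otimes c \mapsto u_{j,\alpha} c\, u_{j,\beta}^*$ identifies
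\[
\Tt := \bigoplus_j M_{T_j} \otimes C_j
\]
with a $C^*$-subalgebra of $C^*(X,\sigma)$ whose unit is $1_Y$. In $\Tt$, define
\begin{align*}
\tilde{s}_W &= \bigoplus_j \big(S_W \otimes 1
  + \delta_{W,W_j}\,\theta_{\varnothing,\alpha_j} \otimes w_j\big) \qquad (W \in \Ww),\\
\partial &= \bigoplus_j \Big(\sum_{|\alpha| = R_j} \theta_{\alpha,\alpha} \otimes 1
  + \sum_{|\alpha| < p_j} \theta_{\alpha,\alpha} \otimes (1 - r_{j,1})\Big).
\end{align*}

\begin{lem}\label{lem:model}
If $x \in \Tt$ and $\partial x = 0$, then $s_W x = \tilde{s}_W x$ and
$s_W^* x = \tilde{s}_W^* x$ for all $W \in \Ww$.
\end{lem}
\begin{proof}
Work in the $j$th summand, and write $u_\alpha$, $w$ and $r$ for $u_{j,\alpha}$, $w_j$ and
$r_{j,1}$. Then $x$ is a sum of terms $u_\alpha c\, u_\beta^*$ in which $|\alpha| < R_j$,
and in which $c = rc$ if $\alpha \in \{\varnothing, \alpha_j\}$. By
Proposition~\ref{prp:towers}(a), $s_Wu_\alpha$ equals $u_{W\alpha}$ if $W\alpha \in T_j$,
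and is zero if $W\alpha \notin T_j \cup \{\mu_j\}$. If $W\alpha = \mu_j$, then
$s_Wu_\alpha r = s_{\mu_j} r = wr$, because $s_{\mu_j}w^*w = w$. This proves the first
identity.

For the second, we have $s_W^*u_{W'\alpha} = \delta_{W,W'}u_\alpha$ whenever
$W'\alpha \in T_j$. For the empty word, $r = ww^*r = s_{\mu_j}w^*r$ gives
$s_W^* r = \delta_{W,W_j}u_{\alpha_j}w^*r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given compact open sets $D' \subseteq D$ and $X' \supseteq D' \cup \sigma(D')$, the groupoid
of $(X', \sigma|_{D'})$ is an open subgroupoid of that of $(X,\sigma)$. The images of the
algebras $C^*(X', \sigma|_{D'})$ form a directed family with dense union in
$C^*(X,\sigma)$. Nuclear dimension does not increase under quotients or direct limits
\cite[Proposition~2.3]{WZ}, so we may assume that $X$ and $D$ are compact.

Put $A = C^*(X,\sigma)$. Given $\Ww$ as above and a finite clopen partition $\mathcal{V}$ of
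$X \setminus D$, let $\Ss = \{s_W, s_W^* : W \in \Ww\} \cup \{1_V : V \in \mathcal{V}\}$.
The algebras generated by the sets $\Ss$ form a directed family with dense union in $A$.
Fix one $\Ss$, a finite subset $\Ff$ of the algebra it generates, and $m \ge 1$. We verify
the hypothesis of Lemma~\ref{lem:criterion} with $\eps = 6\max_{a \in \Ff}\|a\|/m$. This
suffices because $m$ is arbitrary.

For each $n$, apply Proposition~\ref{prp:towers}. The objects constructed below depend on
$n$, which we suppress. For bounded sequences we write $x \approx y$ if $\|x-y\| \to 0$ as
$n \to \infty$, and we call $x$ \emph{central} if $xs \approx sx$ for all $s \in \Ss$. We
shall twice use the following observation.
\begin{itemize}
\item[($*$)] Let $B$ be a sequence of $C^*$-subalgebras of $A$. If $x = x^* \in B$ is
central and $x\Ss \subseteq B$, then $\dist(xa,B) \to 0$ for $a \in \Ff$.
\end{itemize}
Indeed, for any $l \ge 1$ we can write $x = \phi_1(x)\cdots\phi_l(x)$ for fixed continuous
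functions $\phi_i$ vanishing at~0. Each $\phi_i(x)$ is central and multiplies $\Ss$ into
$B$. So $xs_1\cdots s_l \approx \phi_1(x)s_1 \cdots \phi_l(x)s_l \in B$ for $s_i \in \Ss$.

\smallskip
\emph{Step 1: near the periodic points.} Write each $a \in \Ff$, independently of $n$, as a
polynomial in $\Ss$ without constant term. Define $\tilde{a} \in \Tt$ by substituting
$\tilde{s}_W$, $\tilde{s}_W^*$ and $0$ for $s_W$, $s_W^*$ and $1_V$. The norm of $\tilde{a}$
is bounded independently of $n$. For $z \in Z_m$, put
$\Pi(z) = \bigoplus_j \Pi_j(z) \otimes 1$. Since $\varnothing$ and $\alpha_j$ have length
less than $p_j$, the matrix $\Pi_j(z)$ commutes with $\theta_{\varnothing,\alpha_j}$. Hence
$\|[\Pi(z), \tilde{s}_W]\| \le \omega_n(z) \to 0$.

Apply Lemma~\ref{lem:ppi} to $C_j$, with tolerance $1/(n|T_j|^2)$, and with $\Gg$ consisting
of $w_j$ and the matrix entries of the $j$th components of the $\tilde{a}$. We obtain
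$t_j, t'_j, q_j, N_j$ and $N'_j$. Put $t = \bigoplus_j 1 \otimes t_j$, and define $t'$ and
$q$ likewise. These three elements commute with $\bigoplus_j M_{T_j} \otimes 1$, and
$[t,\tilde{s}_W] \approx 0 \approx [t',\tilde{s}_W]$.

Let $x$ be any one of
\begin{equation}\label{eq:list}
\Pi(g)t, \qquad \Pi(g)t', \qquad \Pi(z)t^i \quad
(\text{$z \in \ker\chi$ and $i \ge 0$ fixed}).
\end{equation}
Then $\partial x = \partial x^* = 0$, by Proposition~\ref{prp:towers}(c) and because
$t_j, t'_j \in r_{j,1}C_jr_{j,1}$. Also $x$ asymptotically commutes with the $\tilde{s}_W$
and their adjoints, and is orthogonal to the $1_V$, $V \in \mathcal{V}$, because
$Y \subseteq D$. Lemma~\ref{lem:model}, applied to $x$ and $x^*$, shows that $x$ is central.
Induction on the length of a monomial then gives $xa \approx x\tilde{a}$ for $a \in \Ff$.

Let $e_j \in M_{T_j}$ be the support projection of $\Pi_j(g)$, and define order-zero
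subspaces of $\Tt$ by
\begin{gather*}
L_1 = \bigoplus_j e_jM_{T_j}e_j \otimes N_j, \qquad
L'_1 = \bigoplus_j e_jM_{T_j}e_j \otimes N'_j,\\
L_2 = \bigoplus_j (1-e_j)M_{T_j}(1-e_j) \otimes 1.
\end{gather*}
We claim that, for $a \in \Ff$,
\begin{equation}\label{eq:three}
\dist(\Pi(g)ta, L_1) \to 0, \quad \dist(\Pi(g)t'a, L'_1) \to 0, \quad
\dist(\Pi(b)a, L_2) \to 0.
\end{equation}
For the first, $\Pi(g)ta \approx \Pi(g^{1/2})\,t\tilde{a}\,\Pi(g^{1/2})$, and $t\tilde{a}$
is within $1/n$ of $\bigoplus_j M_{T_j} \otimes N_j$. The second is proved in the same way.
For the third, $\chi(b) = 0$, so $\Pi(b)$ annihilates the terms
$\theta_{\varnothing,\alpha_j} \otimes w_j$ on both sides. Hence
$\Pi(b)a \approx \Pi(b^{1/2})a^\circ\Pi(b^{1/2})$, where
$a^\circ \in \bigoplus_j M_{T_j} \otimes 1$ is defined like $\tilde{a}$ but with those terms
omitted. This element lies in $L_2$ because $bg = 0$.

\smallskip
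\emph{Step 2: the element $h$.} The clopen set $O = X \setminus Y'$ contains no point of
period at most $2n$. Take $M$ from Lemma~\ref{lem:markers}. Let
$\ell(x) \in \{0,1,\dots,\infty\}$ be the first time at which the forward orbit of $x$ meets
$M$, and define a locally constant function by
\[
f(x) = \max\{0,\ 1 - |\ell(x) - n|/n\}.
\]
If $x \in D \setminus M$, then $\ell(\sigma(x)) = \ell(x) - 1$. If $x \in D \cap M$, then
$f(x) = f(\sigma(x)) = 0$. So $|f - f\circ\sigma| \le 1/n$ on $D$, and $f$ is central. Since
$M \cap Y' = \emptyset$, the function $f$ vanishes on $Y$. By~\eqref{eq:gbk} and Step~1,
\[
h := f + \Pi(k) + \Pi(g)t
\]
is a central positive contraction.

\smallskip
\emph{Step 3: the first colour.} The clopen set $D_f = \{x : f(x) > 0\} \subseteq D$
contains no infinite forward orbit, since its points reach $M$. So $A(D_f)$ is AF by
Lemma~\ref{lem:AF}, and it contains $f$ and $f\Ss$. As $fa \approx 1_{D_f}fa1_{D_f}$,
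($*$) yields finite-dimensional $C^*$-subalgebras $L_3 \subseteq 1_{D_f}A(D_f)1_{D_f}$ with
$\dist(fa, L_3) \to 0$ for $a \in \Ff$. Note that $L_3$ is orthogonal to $\Tt$.

Since $t$ commutes with $\Pi(Z_m)$, there is a homomorphism
$\Phi : C([0,1]) \otimes Z_m \to \Tt$ with $\Phi(\phi \otimes z) = \phi(t)\Pi(z)$. Let $U$
be the path of Lemma~\ref{lem:absorb}, and consider the unitary $u = 1 + \Phi(U-1)$ of $A$.
We have
\[
\big\|\Pi(k) + \Pi(g)t - u^*\big(\Pi(b) + \Pi(g)t\big)u\big\| \le 6/m.
\]
The function $U-1$ does not depend on $n$, and is a uniform limit of polynomials in $\tau$
with coefficients in $\ker\chi$. The elements~\eqref{eq:list} are central, so $u$ is
central. Thus, for $a \in \Ff$,
\[
\limsup_n \big\|ha - fa - u^*\big(\Pi(b)a + \Pi(g)ta\big)u\big\| \le 6\|a\|/m.
\]
The subspaces $L_1$ and $L_2$ are orthogonal, and $u^*\Tt u = \Tt$. So
$L = L_3 + u^*(L_1 + L_2)u$ is an order-zero subspace, and~\eqref{eq:three} gives
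$\limsup_n \dist(ha, L) \le 6\|a\|/m$.

\smallskip
\emph{Step 4: an AF algebra for the second colour.} In this step $n$ is fixed. Define an
increasing sequence of clopen sets by
\[
D_K = D \setminus \Big(f^{-1}(1) \cup \bigcup_j V_{j,K}\Big) \qquad (K \ge 1).
\]
No $D_K$ contains an infinite forward orbit. To see this, suppose first that such an orbit
visits $O$ infinitely often. Then it visits $M$ infinitely often, and between consecutive
visits to $M$ it meets $f^{-1}(1)$. Otherwise a tail of the orbit lies in $Y'$, and
Proposition~\ref{prp:towers}(d) shows that it meets some $V_{j,K}$. By Lemma~\ref{lem:AF},
the algebra $B = \overline{\bigcup_K A(D_K)}$ is AF.

If $W\alpha \in T_j$, then $W\alpha\cdot V_j \subseteq D_1$ and
$u_{j,W\alpha} = s_{W\alpha\cdot V_j}u_{j,\alpha}$. So all the $u_{j,\alpha}$ belong to $B$.
We claim that
\begin{equation}\label{eq:ideal}
J_j \subseteq B, \qquad\text{and}\qquad \lim_{K \to \infty} y\,r_{j,K} = 0
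\quad\text{for $y \in J_j$.}
\end{equation}
Write $d_K = 1_{V_j} - r_{j,K}$. The description of $V_{j,K}$ by chains shows that
$d_Kw_j = d_Kw_jd_{K+1}$ and $d_Kw_j^* = d_Kw_j^*d_{K+1}$. We have
$d_Kw_j = s_{V_j \setminus V_{j,K}}u_{j,\alpha_j} \in B$, and hence also
$d_Kw_j^* = d_K(d_{K+1}w_j)^* \in B$. So if $y_1, \dots, y_l \in \{w_j, w_j^*\}$, then
\[
d_1y_1\cdots y_l = (d_1y_1)(d_2y_2)\cdots(d_ly_l)d_{l+1}
\]
belongs to $B$, and its product with $r_{j,K}$ is zero for $K > l$. Since $J_j$ is the
closed span of $(d_1C_j)^*(d_1C_j)$, this proves~\eqref{eq:ideal}. In particular, $B$
contains $\bigoplus_j M_{T_j} \otimes (\CC 1 + J_j)$.

\smallskip
\emph{Step 5: the second colour.} Put
\[
x = 1 - f - \Pi(k+g) + \Pi(g)\,q(1-t)q, \qquad
e' = \bigoplus_j e_j \otimes (1 - q_j).
\]
By Step~4, the self-adjoint element $x$ and the projection $e'$ belong to $B$.
Lemma~\ref{lem:ppi}(3) gives
\begin{equation}\label{eq:second}
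1 - h \approx x + \Pi(g)t',
\end{equation}
and so $x$ is central. We have $x1_{f^{-1}(1)} = 0$. Since $\chi(k+g) = \chi(g) = 1$, we
also have
\[
x1_{V_{j,K}} = \theta_{\varnothing,\varnothing} \otimes q_j(1-t_j)q_jr_{j,K},
\]
which tends to~0 as $K \to \infty$ by~\eqref{eq:ideal}. Hence
$xs_W = \lim_K xs_{W \cap D_K} \in B$ for $W \in \Ww$, and likewise $s_W^*x \in B$. Since
$x$ is central, the proof of ($*$) applies with $s_i\phi_i(x)$ in place of $\phi_i(x)s_i$
whenever $s_i$ is one of the $s_W^*$. So $\dist(xa,B) \to 0$ for $a \in \Ff$.

The relation $(k+g)g = g$ gives $\Pi(k+g)e' = e'$. As $fe' = qe' = 0$, it follows that
$xe' = 0$. Therefore $xa \approx (1-e')xa(1-e')$. The corner $(1-e')B(1-e')$ is AF, so it
has finite-dimensional $C^*$-subalgebras $L_4$ with $\dist(xa, L_4) \to 0$ for $a \in \Ff$.
Since $L'_1 \subseteq e'Ae'$, the sum $L' = L_4 + L'_1$ is an order-zero subspace. By
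\eqref{eq:three} and~\eqref{eq:second}, we have $\dist((1-h)a, L') \to 0$ for $a \in \Ff$.

It remains to note how ($*$) applies to the adjoints in Step~3. There
$fs_W = fs_{W \cap D_f}$ and $s_W^*f$ belong to $A(D_f)$, and the containment
$f\Ss \subseteq A(D_f)$ is to be read, as here, with $f$ placed on the right of each
$s_W^*$. By centrality this changes nothing up to $\approx$. Lemma~\ref{lem:criterion} now
gives $\nucdim(A) \le 1$.
\end{proof}

\section{Graph $C^*$-algebras and other examples}\label{sec:graphs}

In this section we deduce exact values, using that a separable $C^*$-algebra has nuclear
dimension~0 if and only if it is AF \cite[Remarks~2.2(iii)]{WZ}.

\begin{thm}\label{thm:graphs}
Let $E$ be a countable directed graph. Then $\nucdim(C^*(E)) = 1$ if $E$ has a cycle, and
$\nucdim(C^*(E)) = 0$ otherwise.
\end{thm}
\begin{proof}
The boundary-path space $\partial E$ is second countable, totally disconnected, locally
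compact and Hausdorff. The shift $\sigma_E$ is a local homeomorphism defined on the open set
of boundary paths of positive length, and $C^*(E) \cong C^*(\partial E, \sigma_E)$
\cite[Section~2]{BCW}. So $\nucdim(C^*(E)) \le 1$ by Theorem~\ref{thm:main}. The algebra
$C^*(E)$ is AF if and only if $E$ has no cycles \cite{KPR, DT}.
\end{proof}

\begin{cor}\label{cor:surjective}
Let $\sigma$ be a surjective local homeomorphism of a nonempty, compact, totally
disconnected metrizable space $X$. Then $\nucdim(C^*(X,\sigma)) = 1$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main} it suffices to see that $C^*(X,\sigma)$ is not AF. Choose a clopen
set $W$ that $\sigma$ maps bijectively onto $X$. If $W \ne X$, then $s_W$ is a nonunitary
isometry. If $W = X$, then $C^*(X,\sigma) \cong C(X) \rtimes \ZZ$, which has nonzero
$K_1$-group by the Pimsner--Voiculescu sequence.
\end{proof}

Corollary~\ref{cor:surjective} covers every crossed product of the Cantor set by a
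homeomorphism, and in particular the $C^*$-algebra of the lamplighter group
$(\ZZ/2\ZZ) \wr \ZZ$. Through the groupoid model of Brix and Carlsen \cite{BC}, it also
covers the algebra $\Oo_X$ of every nonempty one-sided subshift over a finite alphabet on
which the shift is surjective.

\end{document}
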